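\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{{\rm e}}

\begin{document}
\title{Fast growth of magnetic energy in smooth random flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a magnetic field carried by a smooth incompressible random flow in three dimensions. We prove that its mean energy grows exponentially, at a rate that stays positive as the resistivity tends to zero. The result covers the truncated stochastic Navier--Stokes equations and all homogeneous isotropic renewing flows with bounded smooth velocities that deform the fluid. For spatially mixing flows of the latter kind, the energy per unit volume grows almost surely. The proof combines hypoellipticity and control theory with an indefinite quadratic Lyapunov function.
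\end{abstract}

\maketitle

\section{\bf INTRODUCTION}

\noindent A conducting fluid in chaotic motion stretches magnetic field lines and so amplifies the field. The same motion folds the lines and brings opposite fields together, where the resistivity $\kappa$ destroys them. The flow is called a {\bf fast dynamo} if amplification prevails at an exponential rate that remains positive as $\kappa\to0$ \cite{CG}. For smooth flows this requires exponential stretching \cite{Vishik}. In two dimensions, stretching is never sufficient. In three dimensions, it has been expected since Batchelor's work \cite{Batchelor} that the mean magnetic energy grows in any sufficiently random flow once $\kappa$ is small. This is known as the small-scale, or fluctuation, dynamo.

The expectation rests mainly on two calculations. For Gaussian velocities that are white in time, the two-point function of the field obeys a closed equation, found by Kazantsev \cite{Kaz} and studied rigorously for isotropic flows by Baxendale and Rozovskii \cite{BR}. A finite correlation time has been treated perturbatively \cite{BS} and in special solvable flows \cite{GB}. The second calculation, due to Zel'dovich, Ruzmaikin, Molchanov and Sokoloff \cite{ZRMS} and developed in \cite{CFKV}, allows general time correlations but takes the velocity to be linear in space. It shows that almost all Fourier modes die, while a thin cone of exceptional modes makes the total energy grow. For a bounded flow, however, the linear approximation expires after a time of order $\ln(1/\kappa)$. It therefore does not decide what happens at long times for fixed $\kappa$.

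Positivity of the Lagrangian Lyapunov exponent has since been proved for stochastic fluid models, including the truncated Navier--Stokes equations \cite{BBPS}. Growth of the field at $\kappa=0$ is known for randomized ABC flows \cite{CN}. Fast dynamos with pathwise growth have been built from velocity fields designed for the purpose; see \cite{CSV,Rowan} and the constructions that followed them. We know of no proof of fast dynamo action for the stochastic Navier--Stokes dynamics, truncated or not, or for general flows with a finite correlation time.

Here we give such a proof for the mean energy. Let $\lambda_1\geq\lambda_2\geq\lambda_3$ be the Lagrangian Lyapunov exponents. For the three classes of flows described in Sec.\,\ref{sec:models}, we show that
\begin{equation}\label{gstar}
\gamma_*:=\min(\lambda_1-\lambda_2,\ \lambda_2-\lambda_3)>0 .
\end{equation}
We then show that, for every $\gamma<\gamma_*$, every seed field $B_0$ and all sufficiently small $\kappa$,
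\begin{equation}\label{main}
\E\|B_t\|^2_{L^2}\ \geq\ c\,\ee^{\gamma t}\,\|B_0\|^2_{L^2}\qquad\text{for all }t\geq0,
\end{equation}
with $c>0$ independent of $\kappa$ and $t$. The rate $\gamma_*$ is the one obtained in \cite{ZRMS} for linear velocities. No helicity, short correlation time or closure is assumed. On the torus, our result concerns the expectation, and we do not prove growth in individual realizations.

Our starting point is the method that Gaw\c{e}dzki, Herzog and Wehr \cite{GHW} used for inertial particles. They obtain positive smooth transition densities for a linearized dynamics from H\"ormander's condition and an explicit control, and then project to a compact space of directions. We do the same for the pair formed by a wave vector and a magnetic amplitude. Positivity of the density guarantees that the exceptional cone of \cite{ZRMS} is refilled again and again. To pass from plane waves to the induction equation, we construct a Lyapunov function, which in our case is an indefinite quadratic form in the field. Indefinite forms are a classical tool in hyperbolic dynamics \cite{Lew}. Averaged symbols have been used to prove decay estimates for passive scalars in \cite{BFPS}.

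Sec.\,\ref{sec:models} introduces the flows. Secs.\,\ref{sec:hypo} and \ref{sec:control} treat hypoellipticity and controllability, and Sec.\,\ref{sec:lyap} proves \eqref{gstar}. In Sec.\,\ref{sec:pairs}, we estimate the amplification of plane waves. The Lyapunov function is built in Sec.\,\ref{sec:form}, and the main results, Theorems \ref{th:main} and \ref{th:as}, follow in Sec.\,\ref{sec:growth}. Appendix \ref{app} contains a localization estimate for the induction equation.

\section{\bf THE INDUCTION EQUATION AND THE FLOWS}\label{sec:models}

\noindent The fluid fills $\T^3=(\R/2\pi\Z)^3$ or $\R^3$. We write $\|\cdot\|$ for the $L^2$ norm and $|\cdot|$ for Euclidean and operator norms. In a divergence-free velocity field $v$, the magnetic field obeys
\begin{equation}\label{ind}
\partial_tB+(v\cdot\nabla)B-(B\cdot\nabla)v=\kappa\Delta B,\qquad\nabla\cdot B=0 .
\end{equation}
Let $\varphi_t$ be the flow of $v$ and let $A_t(x)=D\varphi_t(x)\in SL_3:=SL(3,\R)$. The substitution $B_t(\varphi_t(x))=A_t(x)h_t(x)$ turns \eqref{ind} into
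\begin{equation}\label{lag}
\partial_th=\kappa\,A^{-1}\,\nabla\cdot\big(G\,\nabla(Ah)\big),\qquad G=A^{-1}A^{-T},
\end{equation}
where $\nabla\cdot G\nabla$ acts on each component. This parabolic system has a unique solution for $L^2$ data and preserves the divergence constraint. It contains no time derivative of the flow. It thus also applies to velocities that are white in time, for which it is equivalent to the Stratonovich form of \eqref{ind} by the It\^o--Wentzell formula \cite{Kunita}.

Let $H$ be a finite-dimensional Euclidean space of smooth divergence-free vector fields on $\T^3$, with an orthonormal basis $(\sigma_i)$. We assume that for every $x$ the map
\begin{equation}\label{jet}
J_x:\ H\ni\sigma\ \longmapsto\ \big(\sigma(x),\nabla\sigma(x)\big)\in\R^3\times sl_3\qquad\text{is onto}.
\end{equation}
Below, $q_i>0$ are constants and $W^i$ are independent Brownian motions.

\smallskip\noindent{\bf Model I} (velocities correlated in time). Here $v(t)=u_t\in H$, where
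\begin{equation}\label{sde}
du=F(u)\,dt+\sum_iq_i\sigma_i\,dW^i .
\end{equation}
The map $F$ is smooth and satisfies $F(u)\cdot u\leq a-a'|u|^2$ for some $a,a'>0$. The main example is the Galerkin truncation of the Navier--Stokes equations at any viscosity $\nu_0>0$. In that case $H$ consists of the divergence-free fields with wave vectors $0<|k|\leq k_{\max}$, for any $k_{\max}\geq\sqrt2$, and $F(u)=\nu_0\Delta u-\Pi_H(u\cdot\nabla u)$, with $\Pi_H$ the $L^2$ projection on $H$. The choice $F(u)=-u/\tau$ gives Gaussian flows with an arbitrary correlation time $\tau$.

\smallskip\noindent{\bf Model II} (velocities white in time). Here
$$d\varphi_t=v_0(\varphi_t)\,dt+\sum_iq_i\sigma_i(\varphi_t)\circ dW^i,$$
where $v_0$ is any smooth divergence-free field on $\T^3$.

\smallskip\noindent{\bf Model III} (renewing flows in $\R^3$). Taking the renewal time as the unit, let $v(t,x)=w_n(t-n,x)$ for $n\leq t<n+1$. The $w_n$ are independent, identically distributed, divergence-free random fields on $[0,1]\times\R^3$. They and their space derivatives up to order three are continuous and bounded by a non-random constant. Their law is invariant under translations and rotations, and is otherwise arbitrary. We only exclude the case in which $\varphi_1$ is almost surely a translation.

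\smallskip
We write $\PP_u$ and $\E_u$ when $u_0=u$. In Models II and III the variable $u$ is absent, and all conditions on it are to be ignored. In each model, given the past up to an integer time $n$, the process $(u_{n+t},\varphi_{n+t}\circ\varphi_n^{-1})$ has the law of $(u_t,\varphi_t)$ started from $u_n$.

\section{\bf HYPOELLIPTICITY OF THE TANGENT PROCESS}\label{sec:hypo}

\noindent This section and the next concern Models I and II. We first check that the main example is admissible.

\begin{lem}
The Galerkin space with $k_{\max}\geq\sqrt2$ satisfies \eqref{jet}.
\end{lem}

\begin{proof}
For $b\perp k$, the map $J_x$ sends the fields $b\cos(k\cdot(\,\cdot-x))$ and $b\sin(k\cdot(\,\cdot-x))$ to $(b,0)$ and $(0,b\otimes k)$. Let $e_i$ be the coordinate vectors and let $i\neq j$. The choices $(b,k)=(e_i,e_j)$ give all of $\R^3$ and all off-diagonal matrices. The choices $(b,k)=(e_i-e_j,e_i+e_j)$ then give the traceless diagonal matrices.
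\end{proof}

Consider the Markov process $z_t=(u_t,x_t,A_t)$ on $H\times\T^3\times SL_3$, formed by the velocity, a fluid particle and the Jacobian matrix along its path. We allow any initial matrix. The process does not explode: $u_t$ is controlled by the condition on $F$, and the equation for $A_t$ is linear. In Model I its generator is
$$L=X_0+\frac12\sum_iq_i^2\partial_i^2,\qquad X_0=\big(F(u),\ u(x),\ \nabla u(x)A\big),$$
where $\partial_i$ is the derivative along $\sigma_i\in H$.

\begin{prop}\label{prop:hypo}
For $t>0$, the transition probabilities of $z_t$ have densities $p_t(z,z')$ with respect to the product of the Lebesgue and Haar measures. These densities are smooth in $(z,z')$.
\end{prop}

\begin{proof}
In Model I,
$$[\partial_i,X_0]=\big(\partial_iF(u),\ \sigma_i(x),\ \nabla\sigma_i(x)A\big).$$
By \eqref{jet}, these fields together with the $\partial_i$ span the tangent space at every point. In Model II, the noise fields $(\sigma_i(x),\nabla\sigma_i(x)A)$ span it by themselves. H\"ormander's theorem \cite{Hor,IK} gives the claim.
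\end{proof}

\section{\bf CONTROLLABILITY AND MINORIZATION}\label{sec:control}

\noindent As in \cite{GHW}, we prescribe a trajectory and solve for the control that produces it.

\begin{prop}\label{prop:control}
For every $t>0$ and every initial point, the law of $z_t$ has full support.
\end{prop}

\begin{proof}
By the support theorem \cite{SV}, it is enough to join any two points in time $t$ when $\dot W^i$ is replaced by a smooth control. By \eqref{jet}, $J_x$ has the right inverse $J_x^+=J_x^T(J_xJ_x^T)^{-1}$, which is smooth in $x$.

In Model I, let $\bar u(s)$ interpolate linearly between the given initial and final velocities. Since $\T^3\times SL_3$ is connected, there is a smooth curve $(x(s),A(s))$ with the given endpoints such that $(\dot x,\dot AA^{-1})=J_x\bar u$ at $s=0$ and $s=t$. Set
$$u(s)=\bar u(s)+J^+_{x(s)}\big[(\dot x,\dot AA^{-1})(s)-J_{x(s)}\bar u(s)\big].$$
Then $u$ has the required endpoints, $\dot x=u(x)$ and $\dot A=\nabla u(x)A$. The control is read off from $\sum_iq_i\sigma_i\dot W^i=\dot u-F(u)$.

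In Model II, take any smooth curve with the given endpoints and put
$$\sum_iq_i\sigma_i\dot W^i=J_x^+\big[(\dot x,\dot AA^{-1})-(v_0(x),\nabla v_0(x))\big].\qedhere$$
\end{proof}

Let $m$ be the normalized Haar measure on the set $\{M\in SL_3:\ |M|\leq2,\ |M^{-1}|\leq2\}$. It is invariant under multiplication by rotations.

\begin{cor}\label{cor:minor}
There is a probability measure $\nu$ on $H\times\T^3$ with the following property. For every compact $K\subset H$ there is $c_K\in(0,1)$ such that
\begin{equation}\label{minor}
\PP_u\big[(u_1,\varphi_1(x),A_1(x))\in\cdot\,\big]\ \geq\ c_K\,\nu\otimes m\qquad\text{for all }u\in K,\ x\in\T^3 .
\end{equation}
\end{cor}

\begin{proof}
Write $z=(y,M)$ with $y\in H\times\T^3$, and fix $y_0$. By continuity, there are a matrix $M_*$ and a closed ball $U\subset H\times\T^3$ such that $p_{1/2}((y_0,I),(y,M_*))>0$ for $y\in U$. The dynamics commutes with right multiplication of the matrix. Hence, for $z'=(y,M)\in U\times SL_3$,
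$$p_{1/2}\big((y_0,M_*^{-1}M),z'\big)=p_{1/2}\big((y_0,I),(y,M_*)\big)>0 .$$
The continuous function $p_{1/2}(\cdot,z')$ is therefore positive on a nonempty open set. The Chapman--Kolmogorov equation and Proposition \ref{prop:control} give $p_1(z,z')>0$ for every $z$. So $p_1$ has a positive lower bound for $z\in K\times\T^3\times\{I\}$ and $z'\in U\times{\rm supp}\,m$. Take for $\nu$ the uniform distribution on $U$.
\end{proof}

\section{\bf LYAPUNOV EXPONENTS}\label{sec:lyap}

\noindent Put $y_n=(u_n,\varphi_n(x))$ and $M_n=A_n(x)A_{n-1}(x)^{-1}$. Given the past, the law of $(y_n,M_n)$ depends only on $y_{n-1}$.

In Model I, the condition on $F$ yields, by the Krylov--Bogoliubov argument, an invariant measure $\mu$ for $u_t$ with a finite second moment. Since the flow preserves volume, the product $\bar\mu$ of $\mu$ and the uniform distribution on $\T^3$ is invariant for $y_n$. In Model II, $\bar\mu$ is just the uniform distribution. By \eqref{minor}, every invariant probability measure of $y_n$ dominates a multiple of $\nu$. Distinct ergodic measures are mutually singular, so $\bar\mu$ is the only invariant measure and is ergodic. Moreover,
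\begin{equation}\label{dom}
\nu\leq C_1\bar\mu
\end{equation}
for some constant $C_1$. In the stationary state, $\ln|M_1|$ is integrable. Indeed, it is bounded by $C\int_0^1|u_t|\,dt$ in Model I, while in Model II the matrix solves a linear stochastic equation with bounded coefficients. In Model III, homogeneity makes the $M_n$ independent and identically distributed, and they are bounded.

Let $s_1(M)\geq s_2(M)\geq s_3(M)$ be the singular values of $M$. In all three models the multiplicative ergodic theorem gives constants $\lambda_i$ such that $n^{-1}\ln s_i(A_n)\to\lambda_i$ almost surely, with $y_0$ distributed according to $\bar\mu$ in Models I and II. Thus
\begin{equation}\label{gap}
\frac1n\ln g(A_n)\to\gamma_*,\qquad\text{where}\quad g(M):=\min\Big(\frac{s_1}{s_2},\frac{s_2}{s_3}\Big).
\end{equation}

We use the following theorem of Gol'dsheid and Margulis \cite{GM}. Consider independent, identically distributed matrices in $SL_3$ with an integrable logarithm of the norm. If the support of their law generates a Zariski dense subgroup, then their Lyapunov exponents are distinct.

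\begin{prop}\label{prop:simple}
In Models I, II and III, $\gamma_*>0$.
\end{prop}

\begin{proof}
For Models I and II we use the splitting construction \cite[Ch.\,5]{MT}. Fix a compact $K$ with $\mu(K)>0$. Whenever $u_{n-1}\in K$, toss a coin with success probability $c_K$. On success, draw $(y_n,M_n)$ from $\nu\otimes m$. On failure, draw it from the normalized remainder in \eqref{minor}. This does not change the law of the chain.

Let $\tau_1<\tau_2<\cdots$ be the times of success. Since $y_{\tau_j}$ is independent of $M_{\tau_j}$ and of the past, the products $P_j=M_{\tau_{j+1}}\cdots M_{\tau_j+1}$ are independent and identically distributed. By Kac's formula, $\tau_2-\tau_1$ and $\ln|P_1|$ are integrable. The leftmost factor of $P_1$ has law $m$ and is independent of the other factors. So the law of $P_1$ is absolutely continuous, and its support is Zariski dense. The exponents of the sequence $P_j$ are $\lambda_i\,\E(\tau_2-\tau_1)$, and they are distinct.

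In Model III, let $\Gamma$ be the Zariski closure of the group generated by the support of $M_1$. By isotropy, $SO(3)$ normalizes $\Gamma$. As a representation of $SO(3)$, the space $sl_3$ is the sum of two inequivalent irreducible parts, the antisymmetric and the symmetric one. The latter is not a subalgebra. So the Lie algebra of $\Gamma$ is $0$, $so_3$ or $sl_3$.

In the first case $\Gamma$ is finite, hence commutes with the connected group $SO(3)$, hence is trivial. In the second case $\Gamma$ lies in the normalizer of $SO(3)$ in $SL_3$, which is $SO(3)$. In both cases, homogeneity and continuity show that, almost surely, $D\varphi_1(x)$ is a rotation for all $x$. Then $\varphi_1$ is a rigid motion with bounded displacement, that is, a translation. This was excluded, so $\Gamma=SL_3$.
\end{proof}

\section{\bf PROJECTION TO ORTHONORMAL PAIRS}\label{sec:pairs}

\noindent In a linear velocity field, a plane wave with wave vector $k$ and amplitude $b\perp k$ remains a plane wave. Its wave vector becomes $A_t^{-T}k$, and its amplitude is $A_tb$ times a resistive damping factor. The directions of these two vectors form an orthonormal pair, and the space of such pairs is a copy of $SO(3)$. For most pairs the wave vector grows exponentially and the wave is destroyed. The next lemma, a form of the computation in \cite{ZRMS}, measures the contribution of the other pairs.

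\begin{lem}\label{lem:cone}
Let $(k,b)$ be a uniformly distributed orthonormal pair. There is $c_0>0$ such that, for every $M\in SL_3$ with $g(M)\geq8$,
$$\E\Big[\one_{\{|M^{-T}k|\leq1/4\}}\,|Mb|^2\Big]\ \geq\ c_0\,g(M).$$
\end{lem}

\begin{proof}
We may assume that $M={\rm diag}(s_1,s_2,s_3)$. Since $s_1^3=(s_1/s_2)(s_1/s_3)\geq g(M)^3$, we have $s_1\geq8$. Put $s=\min(s_2,1)$ and consider the event
$$s/16\leq|k_2|\leq s/8,\qquad|k_3|\leq s_3/8 .$$
The vector $(k_2,k_3)$ has density at least $1/(2\pi)$ in the unit disc, so this event has probability at least $s\,s_3/(64\pi)$. On it, $|M^{-T}k|^2\leq3/64<1/16$.

Given $k$, we have $b_1=\sqrt{1-k_1^2}\,\cos\theta$ with $\theta$ uniform. With conditional probability at least $2/3$, therefore, $|b_1|\geq|k_2|/2\geq s/32$, and then $|Mb|\geq s_1s/32$. The expectation is thus at least a constant times $s_1^2s^3s_3$. Because $s_1s_2s_3=1$, this product equals $s_1/s_2$ if $s_2\geq1$ and $s_2/s_3$ if $s_2\leq1$.
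\end{proof}

Call a flow {\bf $R$-bounded} on a time interval if $|A_t|$, $|A_t^{-1}|$ and the first two space derivatives of $A_t$ are everywhere at most $R$ during that interval. Corollary \ref{cor:minor} lets us pass from a uniformly distributed pair to an arbitrary one. The price is a constant factor, which the exponential gain absorbs.

\begin{prop}\label{prop:amp}
Let $0<\gamma<\gamma_*$ and $u_0\in H$. There are an integer $T\geq1$, a number $R\geq1$ and a compact set $K\ni u_0$ such that the event
$$\CE=\{u_T\in K\text{ and the flow is $R$-bounded on }[0,T]\}$$
satisfies
\begin{equation}\label{amp}
\E_u\Big[\one_\CE\,\one_{\{|A_T(x)^{-T}k|\leq1/2\}}\,|A_T(x)b|^2\Big]\ \geq\ 2\,\ee^{\gamma T}
\end{equation}
for all $u\in K$, all $x$ and all orthonormal pairs $(k,b)$.
\end{prop}

\begin{proof}
In Model III, $\CE$ is certain if $R$ is large enough in terms of $T$. By homogeneity and isotropy, the left side of \eqref{amp} does not depend on $(x,k,b)$, so it equals its average over the pair. By Lemma \ref{lem:cone}, it is at least $c_0\,\E[g(A_T)\one_{\{g(A_T)\geq8\}}]$. By \eqref{gap}, this exceeds $2\ee^{\gamma T}$ for large $T$.

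In Models I and II, choose a compact $K\ni u_0$ with $C_1\mu(H\setminus K)\leq1/4$, and fix $\gamma'\in(\gamma,\gamma_*)$. Let $\PP_\nu$ refer to the chain $y_n$ started from $\nu$, with $A_0=I$. By \eqref{dom} and \eqref{gap}, we can choose $n$ so large that
$$\PP_\nu\big[g(A_n)<\ee^{\gamma'n}\big]\leq\tfrac14,\qquad\ee^{\gamma'n}\geq8,\qquad\tfrac1{16}c_Kc_0\,\ee^{\gamma'n}\geq3\,\ee^{\gamma(n+1)} .$$
Then choose $R_0$ with $\PP_\nu[|A_n|>R_0]\leq1/4$. Since also $\PP_\nu[u_n\notin K]\leq1/4$, the event
$$\mathcal A=\{u_n\in K,\ \ g(A_n)\geq\ee^{\gamma'n},\ \ |A_n|\leq R_0\}$$
has $\PP_\nu$-probability at least $1/4$. Put $T=n+1$ and
$$Y=\one_{\{u_T\in K\}}\,\one_{\{|A_T^{-T}k|\leq1/2\}}\,\min\big(|A_Tb|^2,\,4R_0^2\big).$$

Apply the Markov property at time $1$ together with \eqref{minor}. It follows that $\E_uY$ is at least $c_K$ times the expectation of the same expression with $(u_T,A_T)$ replaced by $(u_n,A_nM)$. Here $(u_n,A_n)$ is sampled from $\PP_\nu$, and $M$ is independent with law $m$. We may further replace $M$ by $OM$, where $O$ is an independent uniform rotation.

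The vectors $M^{-T}k$ and $Mb$ are orthogonal, with lengths in $[1/2,2]$. After rotation by $O$, their directions form a uniformly distributed pair. On $\mathcal A$ the truncation at $4R_0^2$ has no effect, and Lemma \ref{lem:cone} gives
$$\E_uY\ \geq\ c_K\,\PP_\nu[\mathcal A]\,\frac{c_0}4\,\ee^{\gamma'n}\ \geq\ 3\,\ee^{\gamma T}.$$

Finally, the probability that the flow is not $R$-bounded on $[0,T]$ tends to zero as $R\to\infty$, uniformly in $u\in K$. In Model I this follows from It\^o's formula for $|u_t|^2$ and Gronwall's inequality. In Model II it follows from the smoothness of the stochastic flow \cite{Kunita}. Since $Y\leq4R_0^2$, removing that event costs at most $\ee^{\gamma T}$ when $R$ is large.
\end{proof}

\section{\bf A QUADRATIC LYAPUNOV FUNCTION}\label{sec:form}

\noindent Fix $\gamma,T,R,K$ and $\CE$ as in Proposition \ref{prop:amp}, and let $\Lambda=\ee^{\gamma T}$. Choose $\rho>0$ with $R^2\exp(-2T\rho^2/R^2)\leq1/2$, and set
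$$N=4TR^2,\qquad\beta=\frac{\ee^{-N\rho^2}}{2R^2}\leq\frac12 .$$
None of these constants depends on $\kappa$. Our Lyapunov function is
\begin{equation}\label{Q}
Q(B)\ =\ \|\ee^{N\kappa\Delta/2}B\|^2-\beta\|B\|^2\ =\ \int\big(\ee^{-N\kappa|k|^2}-\beta\big)\,|\hat B(k)|^2\,dk .
\end{equation}
The Fourier transform is unitary, and on the torus $dk$ is the counting measure on $\Z^3$.

The first term in \eqref{Q} rewards a decrease of the wave vector by more than the resistive damping can take away. The second term is needed because the errors in the plane wave approximation are proportional to the total energy. It makes $Q$ negative on very short waves, so that their destruction by resistivity \emph{increases} $Q$. This leaves a margin at every wave vector, and the margin absorbs the errors.

For $0<\kappa\leq1$, let $\ell=\kappa^{1/4}$. Choose a smooth, locally finite family of real functions $\chi_j$, supported in balls of radius $\ell$ with centers $x_j$, such that
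\begin{equation}\label{part}
\sum_j\chi_j^2=1,\qquad\sum_j|\nabla\chi_j|^2\leq C\ell^{-2},\qquad\sum_j|\nabla^2\chi_j|^2\leq C\ell^{-4}.
\end{equation}
Write $f_j=\chi_jf$. The following deterministic lemma is proved in Appendix \ref{app}.

\begin{lem}\label{lem:freeze}
Let a volume-preserving flow be $R$-bounded on $[0,S]$, and let $B_t$ be the solution with $B_0=f\in L^2$. There is a constant $C$, depending only on $R$ and $S$, such that for $0\leq s\leq t\leq S$ we have $\|B_t\|\leq C\|B_s\|$ and
$$\Big|\,\|B_t\|^2-\sum_j\int|A_t(x_j)\hat f_j(k)|^2\,\ee^{-2\kappa\int_0^t|A_r(x_j)^{-T}k|^2dr}\,dk\,\Big|\ \leq\ C\kappa^{1/4}\|f\|^2 .$$
\end{lem}

For $u\in K$, a point $x$ and $\xi\in\R^3$, put $\xi_t=A_t(x)^{-T}\xi$. Define the real symmetric matrix
$$\Xi(u,x,\xi)=\E_u\Big[\one_\CE\,\big(\ee^{-N|\xi_T|^2}-\beta\big)\,\ee^{-2\int_0^T|\xi_t|^2dt}\,A_T(x)^TA_T(x)\Big]-\Lambda\big(\ee^{-N|\xi|^2}-\beta\big)I .$$

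\begin{lem}\label{lem:symbol}
There is a constant $C$ such that, for all $u\in K$, all $x$, all $\xi\in\R^3$ and all $b\in\mathbb C^3$,
$$\bar b\cdot\Xi(u,x,\xi)\,b\ \geq\ \frac\beta4\,|b|^2-C\,|\xi\cdot b|^2 .$$
\end{lem}

\begin{proof}
Separating real and imaginary parts, we may take $b$ real. On $\CE$ we have $|\xi|/R\leq|\xi_t|\leq R|\xi|$. If in addition $|\xi_T|\leq|\xi|/2$, then the choice of $N$ gives
$$\ee^{-N|\xi_T|^2}\,\ee^{-2\int_0^T|\xi_t|^2dt}\ \geq\ \ee^{-(N/4+N/2)|\xi|^2}\ \geq\ \ee^{-N|\xi|^2}.$$

Suppose first that $b\perp\xi$ and $|b|=1$. We bound the term containing $\ee^{-N|\xi_T|^2}$ from below by \eqref{amp}, with $k=\xi/|\xi|$. If $\xi=0$, we use any unit vector $k\perp b$ instead. In the term containing $\beta$, we use $|A_T|\leq R$ and $|\xi_t|\geq|\xi|/R$. The result is
$$b\cdot\Xi b\ \geq\ \Lambda\,\ee^{-N|\xi|^2}+\beta\Big(\Lambda-R^2\,\ee^{-2T|\xi|^2/R^2}\Big).$$
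For $|\xi|\leq\rho$ the first term is at least $\beta R^2$. For $|\xi|\geq\rho$ the bracket is at least $1/2$. In both cases,
\begin{equation}\label{perp}
b\cdot\Xi b\geq\frac\beta2\,|b|^2\qquad\text{whenever }\xi\cdot b=0 .
\end{equation}

In particular, $\Xi(u,x,0)\geq\beta/2$. Since $|\Xi(u,x,\xi)-\Xi(u,x,0)|\leq C|\xi|^2$ uniformly, there is $\epsilon>0$ such that $\Xi\geq\beta/4$ for $|\xi|\leq\epsilon$.

For $|\xi|>\epsilon$, write $b=b'+b''$ with $b'\perp\xi$ and $b''$ parallel to $\xi$. We have $|\Xi|\leq C_2:=R^2+\Lambda$, so \eqref{perp} gives
$$b\cdot\Xi b\ \geq\ \frac\beta2|b'|^2-2C_2|b'||b''|-C_2|b''|^2\ \geq\ \frac\beta4|b|^2-C|b''|^2 .$$
It remains to note that $|b''|\leq|\xi\cdot b|/\epsilon$.
\end{proof}

\begin{prop}\label{prop:Q}
There is $\kappa_0>0$ such that, for $0<\kappa\leq\kappa_0$, $u\in K$ and every divergence-free $B_0=f\in L^2$,
$$\E_u\big[\one_\CE\,Q(B_T)\big]\ \geq\ \Lambda\,Q(f).$$
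\end{prop}

\begin{proof}
The field $\ee^{N\kappa\Delta/2}B_T$ is the solution at time $T+N/2$ for the flow that is stopped at time $T$. On $\CE$, the stopped flow is $R$-bounded. We apply Lemma \ref{lem:freeze} to it at the times $T$ and $T+N/2$, which gives an expression for $Q(B_T)$. We apply the same lemma to the fluid at rest at the times $0$ and $N/2$, which gives an expression for $Q(f)$. Taking expectations, we obtain
$$\E_u\big[\one_\CE Q(B_T)\big]-\Lambda Q(f)\ \geq\ \sum_j\int\overline{\hat f_j(k)}\cdot\Xi(u,x_j,\sqrt\kappa\,k)\,\hat f_j(k)\,dk-C\kappa^{1/4}\|f\|^2 .$$
By \eqref{part}, $\sum_j\|f_j\|^2=\|f\|^2$. Since $\nabla\cdot f_j=f\cdot\nabla\chi_j$, we also have
$$\sum_j\int|\sqrt\kappa\,k\cdot\hat f_j(k)|^2\,dk=\kappa\sum_j\|f\cdot\nabla\chi_j\|^2\leq C\kappa^{1/2}\|f\|^2 .$$
By Lemma \ref{lem:symbol}, the difference is therefore at least $(\beta/4-C\kappa^{1/4})\|f\|^2$. This is nonnegative for small $\kappa$.
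\end{proof}

\section{\bf GROWTH OF THE MAGNETIC ENERGY}\label{sec:growth}

\subsection{Mean energy}
Proposition \ref{prop:Q} holds for all divergence-free fields, whatever the sign of $Q$. It can therefore be iterated indefinitely, with no restriction to times of order $\ln(1/\kappa)$.

\begin{theo}\label{th:main}
Consider Model I, II or III, with any initial velocity in Model I. Then $\gamma_*>0$. For every $\gamma\in(0,\gamma_*)$ there are $c,\kappa_0>0$ such that
\begin{equation}\label{growth}
\E\|B_t\|^2\ \geq\ c\,\ee^{\gamma t}\,\|B_0\|^2\qquad\text{for all }t\geq0,
\end{equation}
whenever $0<\kappa\leq\kappa_0$ and the divergence-free field $B_0$ satisfies $\kappa\|\nabla B_0\|^2\leq c\|B_0\|^2$. For any fixed divergence-free $B_0\in L^2$, the bound \eqref{growth} holds for all sufficiently small $\kappa$.
\end{theo}

\begin{proof}
The first claim is Proposition \ref{prop:simple}. Let $I_n$ be the indicator that the event $\CE$ occurs in each of the first $n$ periods of length $T$, the flow being restarted from the identity in each period. If $I_n=1$, then $u_{nT}\in K$, and Lemma \ref{lem:freeze} gives $\|B_{nT}\|\leq C^n\|B_0\|$. By the Markov property and Proposition \ref{prop:Q},
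$$\E\big[I_{n+1}Q(B_{(n+1)T})\big]\ \geq\ \Lambda\,\E\big[I_nQ(B_{nT})\big]\ \geq\ \cdots\ \geq\ \Lambda^{n+1}Q(B_0).$$

Let $nT\leq t\leq(n+1)T$. If $I_{n+1}=1$, then
$$Q(B_{(n+1)T})\leq\|B_{(n+1)T}\|^2\leq C\|B_t\|^2 .$$
Hence $C\,\E\|B_t\|^2\geq\ee^{\gamma t}Q(B_0)$, provided that $Q(B_0)\geq0$. Finally,
$$Q(B_0)\geq\tfrac12\|B_0\|^2-N\kappa\|\nabla B_0\|^2,$$
which is at least $\frac14\|B_0\|^2$ if $c\leq1/(4N)$. For a fixed $B_0\in L^2$, dominated convergence gives $Q(B_0)\to(1-\beta)\|B_0\|^2$ as $\kappa\to0$.
\end{proof}

\begin{rem}
The proof uses only realizations in which the flow is $R$-bounded in every period up to time $t$. The growth is thus not an effect of the unbounded tails of the noise.
\end{rem}

\begin{rem}
The exclusion made in Model III is necessary. If $\varphi_1$ is almost surely a translation, then $A_1=I$, and \eqref{energy} below gives $\|B_n\|^2\leq\ee^{C\kappa n}\|B_0\|^2$. A bounded smooth homogeneous isotropic renewing flow is therefore a fast dynamo in the mean square if and only if it deforms the fluid over a renewal period with positive probability.
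\end{rem}

\subsection{Energy per unit volume}
In infinite space, the expectation is realized by spatial averaging in a single flow. Let $f\neq0$ be a smooth, compactly supported, divergence-free field. Let $\varepsilon_j$, $j\in\Z^3$, be independent symmetric signs, independent of the flow. We take the bounded seed field
$$B_0=\sum_{j\in\Z^3}\varepsilon_jf(\cdot-j).$$

\begin{theo}\label{th:as}
In Model III, assume also that the law of $w_0$ is mixing under space translations. For every $\gamma\in(0,\gamma_*)$ there are $c,\kappa_0>0$ with the following property. For each $\kappa\in(0,\kappa_0]$, almost surely, the bounded solution of \eqref{ind} with this seed satisfies
$$\lim_{L\to\infty}\frac1{(2L)^3}\int_{[-L,L]^3}|B_n(x)|^2\,dx\ \geq\ c\,\ee^{\gamma n}\qquad\text{for all }n\in\mathbb N .$$
\end{theo}

\begin{proof}
Let $B^j_t$ be the solution with initial value $f(\cdot-j)$. By the Feynman--Kac formula, $|B^j_t(x)|$ is at most $\ee^{Ct}$ times the average of $|f(\cdot-j)|$ over the endpoint of the backward diffusing trajectory from $x$. So $B_t=\sum_j\varepsilon_jB^j_t$, and the series converges absolutely and boundedly. Orthogonality of the signs and homogeneity of the flow give
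$$\E\int_{[0,1]^3}|B_n|^2=\sum_j\E\int_{[0,1]^3}|B^j_n|^2=\E\|B^0_n\|^2 .$$
The action of $\Z^3$ on $(w_0,\dots,w_{n-1},\varepsilon)$ is a product of mixing actions, hence ergodic. By the ergodic theorem, the limit in the statement exists almost surely and equals $\E\|B^0_n\|^2$. Now apply Theorem \ref{th:main} to $f$.
\end{proof}

\section{\bf CONCLUSIONS}

\noindent We have shown that the mechanism found in \cite{ZRMS} for linear velocity fields operates at all times in smooth random flows, and that it makes them fast dynamos in the mean square. Apart from the Markov property, the only probabilistic input to the last step is inequality \eqref{amp}, which involves the Jacobian matrix along a single fluid trajectory. We derived it from hypoellipticity and controllability on the torus, and from isotropy in infinite space. The dimension enters through Lemma \ref{lem:cone}. In the plane, $|Mb|=|M^{-T}k|$ for every orthonormal pair, so that no such gain is possible.

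Several questions remain. Does the energy on the torus grow almost surely, at a rate uniform in $\kappa$? Our argument does not control the fluctuations of $Q(B_{nT})$, which may be large when the field is concentrated in space. Does \eqref{amp} hold for untruncated hyperviscous Navier--Stokes equations, or when only a few modes are forced? Finally, what is the exact limit of the growth rate as $\kappa\to0$? We expect it to exceed $\gamma_*$ in general, because of fluctuations of the finite-time Lyapunov exponents \cite{CFKV}.

\appendix
\section{}\label{app}

\noindent We prove Lemma \ref{lem:freeze} by the standard method of freezing coefficients. All constants depend only on $R$ and $S$. Expanding the derivatives in \eqref{lag}, we get
$$\partial_th=\kappa\nabla\cdot(G\nabla h)+\kappa\,\mathcal Rh,\qquad|\mathcal Rh|\leq C(|\nabla h|+|h|).$$
Here $R^{-2}\leq G\leq R^2$ and $|\nabla G|\leq C$. Consequently,
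\begin{equation}\label{energy}
\frac d{dt}\|h\|^2+c\,\kappa\|\nabla h\|^2\leq C\kappa\|h\|^2 .
\end{equation}
Since $\|B_t\|=\|A_th_t\|$, this proves $\|B_t\|\leq C\|B_s\|$. It also gives
\begin{equation}\label{energy2}
\sup_{t\leq S}\|h_t\|^2+\kappa\int_0^S\|\nabla h_t\|^2\,dt\leq C\|f\|^2 .
\end{equation}

The localized field $h_j=\chi_jh$ satisfies $\partial_th_j=\kappa\nabla\cdot(G\nabla h_j)+\kappa r_j$, where
$$r_j=\chi_j\mathcal Rh-2\nabla\chi_j\cdot G\nabla h-\big(\nabla\cdot G\nabla\chi_j\big)h .$$
By \eqref{part},
\begin{equation}\label{sums}
\begin{aligned}
\sum_j\|r_j\|^2&\leq C\big(\ell^{-2}\|\nabla h\|^2+\ell^{-4}\|h\|^2\big),\\
\sum_j\|\nabla h_j\|^2&\leq C\big(\|\nabla h\|^2+\ell^{-2}\|h\|^2\big).
\end{aligned}
\end{equation}

Let $G_j(t)=G(t,x_j)$, and let $\tilde h_j$ solve $\partial_t\tilde h_j=\kappa\nabla\cdot(G_j\nabla\tilde h_j)$ with $\tilde h_j(0)=f_j$. Its Fourier transform is
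\begin{equation}\label{frozen}
\exp\Big(-\kappa\int_0^t|A_r(x_j)^{-T}k|^2\,dr\Big)\,\hat f_j(k).
\end{equation}
The difference $d_j=h_j-\tilde h_j$ vanishes at $t=0$ and obeys
$$\partial_td_j=\kappa\nabla\cdot(G_j\nabla d_j)+\kappa\nabla\cdot\big((G-G_j)\nabla h_j\big)+\kappa r_j .$$
On the support of $h_j$ we have $|G-G_j|\leq C\ell$. Multiplying by $d_j$, integrating and absorbing the term with $\nabla d_j$, we find
$$\frac d{dt}\|d_j\|^2\leq C\kappa\ell^2\|\nabla h_j\|^2+\kappa^2\|r_j\|^2+\|d_j\|^2 .$$
We sum over $j$ and use Gronwall's inequality together with \eqref{energy2} and \eqref{sums}. Since $\ell=\kappa^{1/4}$,
$$\sum_j\|d_j(t)\|^2\leq C\big(\ell^2+\kappa+\kappa\ell^{-2}+\kappa^2\ell^{-4}\big)\|f\|^2\leq C\kappa^{1/2}\|f\|^2 .$$

Now $\|B_t\|^2=\sum_j\|A_th_j\|^2$, and $\|A_th_j-A_t(x_j)\tilde h_j\|\leq C\ell\|h_j\|+C\|d_j\|$. The triangle inequality for square-summable sequences yields
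$$\Big|\,\|B_t\|-\Big(\sum_j\|A_t(x_j)\tilde h_j\|^2\Big)^{1/2}\Big|\leq C\kappa^{1/4}\|f\| .$$
Both terms on the left are at most $C\|f\|$, so their squares differ by at most $C\kappa^{1/4}\|f\|^2$. Plancherel's identity and \eqref{frozen} complete the proof. \qed

\end{document}
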